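\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\E}{{\mathbf E}}
\def\P{{\mathbf P}}

\begin{document}

\title[The critical contact process can survive]{The critical contact process in a random environment can survive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical contact process dies out, with or without a drift. Steif and Warfheimer showed that critical extinction persists in an environment which evolves independently at different sites. We prove that it can fail in a static i.i.d.\ environment. Our example is a nearest-neighbor contact process on $\Z$ with a drift, whose infection rates are bounded and bounded away from zero. It survives at its critical value, where the survival probability jumps from $0$ to a value that can be arbitrarily close to $1$. The density of the upper invariant measure has the same jump. We deduce this from a dichotomy for a general class of environments: the survival probability is either zero or close to one.
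\end{abstract}

\maketitle

\section{Introduction and main results}

The contact process on $\Z$ is a Markov process $\{\xi_t\}_{t\ge0}$ whose state is the set of infected sites. We allow the infection rates to depend on the edge and on the direction:
\[
\begin{array}{ll}
\text{transition}&\qquad\text{rate}\\[3pt]
\text{an infected site $x$ recovers}&\qquad 1\\
\text{an infected site $x$ infects $x+1$}&\qquad\lambda_x\\
\text{an infected site $x+1$ infects $x$}&\qquad\rho_x .
\end{array}
\]
The process \emph{survives} if, started from $\{0\}$, it has positive probability of never becoming empty. Otherwise it \emph{dies out}. When all infection rates are multiplied by a parameter, there is a critical value that separates the two behaviors. We refer to Liggett \cite{Lig99} for background. For constant rates the behavior at the critical value was settled by Bezuidenhout and Grimmett \cite{BG} in the symmetric case, and by Bezuidenhout and Gray \cite{BGray} without symmetry.

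\begin{theorem}[Bezuidenhout, Grimmett and Gray]\label{t:BG}
The critical contact process with translation invariant, finite range rates dies out.
\end{theorem}

Much work has gone into extending this theorem to random media. Steif and Warfheimer \cite{SW} proved it for the model of Broman \cite{Broman}, in which the recovery rates are independent two-state Markov chains. Remenik \cite{Rem} and Seiler and Sturm \cite{SS} treated other evolving environments, and Garet and Marchand \cite{GM} treated branching random walks in a space-time environment. In all these models the medium is refreshed as time passes.

The static case, in which the rates are i.i.d.\ and fixed for all time, goes back to Bramson, Durrett and Schonmann \cite{BDS}. Liggett \cite{Lig92} studied it on $\Z$ with possibly different rates in the two directions; see also \cite{NV}. Block constructions are available in a half-space \cite{CY,Yao}. It is natural to ask whether Theorem~\ref{t:BG} holds for all bounded i.i.d.\ rates. Our first result shows that it does not.

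From now on the pairs $(\lambda_x,\rho_x)$, $x\in\Z$, are i.i.d.\ and bounded. We write $\PP$ and $\EE$ for the law of this environment and its expectation, and $\P$ and $\E$ for the process in a given environment. Put
\[
\theta=\EE\,\P[\,\xi^{\{0\}}_t\ne\emptyset\ \ \forall t\ge0\,].
\]
Consider first random conductances with a drift:
\begin{equation}\label{e:model}
\lambda_x=\lambda\kappa_x,\qquad\rho_x=b\lambda\kappa_x,\qquad\kappa_x\text{ uniformly distributed on }[\delta,1].
\end{equation}
For fixed $\delta$ and $b$, let $\lambda_c=\inf\{\lambda:\theta(\lambda)>0\}$.

\begin{theorem}\label{t:main}
Let $\epsilon\in(0,1/2)$. For every sufficiently small $\delta>0$ there is $b_0>0$ such that, for all $b\in[0,b_0]$, the process \eqref{e:model} has $0<\lambda_c<\infty$ and
\[
\theta(\lambda_c)\ge1-\epsilon .
\]
The critical process survives in almost every environment. The mean density of the upper invariant measure is $0$ for $\lambda<\lambda_c$ and at least $1-\epsilon$ at $\lambda_c$.
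\end{theorem}

The jump comes from our second result, which says that intermediate values of $\theta$ are impossible. We assume that
\begin{equation}\label{e:hyp}
\rho_0\le\tfrac12\quad\text{a.s.},\qquad \PP[\,\lambda_0\le au\,]\le a\,\PP[\,\lambda_0\le u\,]\quad\text{for all }a,u\in(0,1].
\end{equation}

\begin{theorem}\label{t:gap}
For every $\epsilon\in(0,1/2)$ there are $\Lambda\ge1$ and $p\in(0,1)$ with the following property. If \eqref{e:hyp} holds and $\PP[\lambda_0<\Lambda]\le p$, then either $\theta=0$ or $\theta\ge1-\epsilon$.
\end{theorem}

Here is the picture behind the proof. The infection travels to the right as a pulse, which needs a time of order $x$ to pass the site $x$. An edge near $x$ whose rate is much smaller than $1/x$ stops the pulse. So does a group of moderately weak edges, and we call any such obstacle a barrier. Barriers that are close to each other combine into a stronger one. We show that if barriers were frequent enough to stop the pulse with substantial probability, then their combinations would stop it almost surely.

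This is the type of dichotomy found by Aizenman and Newman \cite{AN} for percolation with connection probabilities of order $|x-y|^{-2}$, and it is the model for Theorem~\ref{t:gap}. When $\rho_x\equiv0$ one can read space as time, and the process resembles oriented percolation with random layers. For such a model Kesten, Sidoravicius and Vares \cite{KSV} proved survival by grouping bad layers into a hierarchy of clusters. In the physics literature, Vojta and Hoyos \cite{VH} (see also \cite{BVH}) derived flow equations of Kosterlitz--Thouless type for rates that vary in time. They predicted a continuous transition with logarithmic decay at criticality. Juh\'asz \cite{Juh} studied the disordered contact process with a drift by non-rigorous renormalization. The idea of merging barriers scale by scale is taken from these works. A scheme with fixed thresholds loses a constant at each merger, and so does not reach the critical point. We therefore measure barriers by exact crossing probabilities, and bound their frequency using only the assumption that the process survives.

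Section 2 contains preliminaries. In Section 3 we introduce good blocks and prove Theorems~\ref{t:main} and \ref{t:gap}, assuming an estimate on the probability of bad blocks. That estimate is proved in Section 4.

\section{Some preliminaries}

We use the graphical representation on $\Z\times\RR$. Given the environment, there are independent Poisson processes of recovery marks at each site (rate $1$), of arrows from $x$ to $x+1$ (rate $\lambda_x$), and of arrows from $x+1$ to $x$ (rate $\rho_x$). A \emph{path} moves forward in time, avoids recovery marks and may follow arrows. The measure $\P$ is invariant under time shifts and satisfies the Harris and BK inequalities; see \cite{BG91,Lig99}. Two further facts will be used often.

\emph{Switching.} If one path is weakly to the left of another at some time, and weakly to its right at another time, then they have a common point in between. There we may switch from either path to the other.

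\emph{Reflection.} The map $(x,t)\mapsto(-x,-t)$, together with reversal of the arrows, gives the graphical representation of the reflected environment. Arrows to the right remain arrows to the right, and the law of the environment is unchanged.

We assume \eqref{e:hyp} throughout. Its first part gives a drift that is uniform in the environment.

\begin{defin}
A set $A\subseteq\Z\times\RR$ is \emph{$w$-tame} if $t-s<4(y-x)+w$ for every path from $(x,s)$ to $(y,t)$ that has an endpoint in $A$.
\end{defin}

\begin{lemma}\label{l:tame}
A set covered by $k$ segments $\{x\}\times[s,s+1]$ is $w$-tame with probability at least $1-Cke^{-w/12}$.
\end{lemma}

\begin{proof}
Let $l_t$ be the leftmost site reached at time $t$ from $\{0\}\times[0,1]$, with $l_t=\infty$ if there is none. The variable $\sup_{t\le1}(-l_t)$ is dominated by a Poisson variable of mean $1/2$. After time $1$, $l_t$ decreases by one at rate at most $1/2$ and increases by at least one at rate $1$. Since $\frac12(e^{1/3}-1)+e^{-1/3}-1\le-\frac1{12}$, the process $\exp(t/12-l_t/3)$, $t\ge1$, is a supermartingale. The maximal inequality handles paths that start in the segment, and reflection handles paths that end there.
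\end{proof}

Spatial intervals $I=[x,y]$ have integer endpoints, and $|I|=y-x$. Two intervals \emph{meet} if they share an edge.

\begin{defin}
A \emph{crossing} of $[x,y]$ is a path that begins with an arrow from $x$ to $x+1$, ends with an arrow from $y-1$ to $y$, and stays in $(x,y)$ in between. The times of these arrows are its \emph{entry} and its \emph{exit}.
\end{defin}

A path from $x$ to $y$ contains a crossing of every subinterval of $[x,y]$. Crossings of intervals that do not meet depend on disjoint sets of marks and arrows. Define
\begin{align*}
\pi[x,y]&=\P[\,\text{a path inside $[x,y]$ leads from $(x,0)$ to the site $y$}\,],\\
S^w_x(y)&=\P[\,\text{some crossing of $[x,y]$ enters during $[0,w]$}\,],
\end{align*}
with $S^w_x(x)=1$. The strong Markov property at the first visit to $y$ gives
\begin{equation}\label{e:super}
\pi[x,z]\ge\pi[x,y]\,\pi[y,z],\qquad S^w_x(z)\ge S^w_x(y)\,\pi[y,z]\qquad(x<y\le z).
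\end{equation}

We next define the resistance of an interval $I$, which measures the waiting time between independent crossings. For $z\in I$, let $e^{-V_z(w)}$ be the probability that no crossing of $I$ visits $z$ during $[0,w]$. By the Harris inequality $V_z$ is subadditive, so we may put
\[
\frac1{R(I)}=\lim_{w\to\infty}\frac{V_z(w)}w=\inf_{w>0}\frac{V_z(w)}w .
\]
The limit does not depend on $z$. To see this, consider the decreasing event that during each of $[-1,0]$ and $[w,w+1]$ every site of $I$ has a recovery mark and no edge of $I$ has an arrow. Its probability is positive and does not depend on $w$. On it, every crossing that is present during $[0,w]$ is confined to $[-1,w+1]$. So $V_z(w)\le V_{z'}(w+2)+O(1)$ for all $z,z'\in I$.

\begin{lemma}\label{l:R}
The resistance is increasing in $I=[x,y]$, and the following hold.
\begin{enumerate}
\item[(a)] A given site of $I$ is visited by a crossing during a given time interval of length $w$ with probability at least $1-e^{-w/R(I)}$.
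\item[(b)] Let $a\in\RR$. If with probability at least $q$ some crossing lies in the set $\{(z,t):0\le t-az\le w\}$, then $R(I)\le w/q$.
\item[(c)] If $w\ge|I|/3$, then $S^w_x(y)\le Cw/R(I)+Ce^{-cw}$. The same bound holds for the probability that some crossing exits during $[0,w]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Monotonicity and (a) follow from the definition. For (b), time shifts of the set by multiples of $w$ give independent events. If $\{x\}\times[0,w]$ is $w$-tame, a crossing that enters during $[0,w]$ exits by time $14w$. So (c) follows from (b), Lemma~\ref{l:tame} and reflection.
\end{proof}

Let $F_I(s)$ be the last exit of a crossing of $I$ with entry at most $s$. Let $E_I(s)$ be the first exit of a crossing with entry at least $s$. Both are increasing in $s$.

\begin{lemma}\label{l:link}
Let $s$ be the entry of some crossing of $I$, and $t$ the exit of some crossing of $I$. If $E_I(s)\le t\le F_I(s)$, then there is a crossing with entry $s$ and exit $t$.
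\end{lemma}

\begin{proof}
If the time interval of one crossing contains that of another, we can switch between them. Apply this to the crossing with entry $s$ and to the two extremal crossings. We obtain crossings with entry $s$ and exits $t^-\le t\le t^+$. The time interval of the crossing with exit $t$ either contains $[s,t^-]$ or is contained in $[s,t^+]$, so we can switch once more.
\end{proof}

\begin{lemma}\label{l:clean}
Let $\epsilon\in(0,1/2)$. There are $\Lambda\ge1$, $C<\infty$ and $0<8v<\beta<1$ such that, if $\lambda_z\ge\Lambda$ on all edges of $I=[x,y]$, then $\pi[x,y]\ge1-\epsilon/4$ and $R(I)\le C$. Moreover, uniformly over such environments,
\[
\P[\,F_I(0)\ge(\beta+8v)|I|,\ E_I(0)\le(\beta-8v)|I|\,]\to1\quad\text{as }|I|\to\infty .
\]
\end{lemma}

\begin{proof}
Let $h>0$. Call $(z,k)\in\Z^2$ open if $\{z,z+1\}\times[kh,(k+2)h]$ has no recovery mark and there is an arrow from $z$ to $z+1$ during $(kh,(k+1)h)$. Then $(z,kh)$ is connected to both $(z+1,(k+1)h)$ and $(z+1,(k+2)h)$. In the coordinates $(z,2k-3z)$ this is a finitely dependent oriented site percolation. For small $h$ and large $\Lambda$ it dominates an independent one of density arbitrarily close to $1$, by \cite{LSS}.

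At high density, a site starts an infinite open path with probability at least $1-\epsilon/4$, one of $n$ consecutive sites does so with probability at least $1-Ce^{-cn}$, and the edge speed exceeds $1/2$; see \cite{Dur}. These three facts give the three claims, with $\beta=3h/2$ and $v=h/32$.
\end{proof}

We now fix $\epsilon$, and with it $\Lambda$, $\beta$ and $v$. The positive constants $c$ and $C$, and the meaning of ``large'', depend only on $\epsilon$. In particular they do not depend on the law of the environment.

\section{Proofs of Theorems \ref{t:main} and \ref{t:gap}}

Put
\[
\alpha=\tfrac1{200},\qquad\ell_n=\lceil n^\alpha\rceil,\qquad L_n=\ell_1\ell_2\cdots\ell_n .
\]
Then $\log L_n\sim\alpha n\log n$, and $L_n/L_{n-i}\sim n^{i\alpha}$ for fixed $i$. An \emph{$n$-block} is an interval $I=[kL_n,(k+1)L_n]$. It consists of $\ell_n$ blocks of level $n-1$, its \emph{children}. We write $3I$ for the union of $I$ and its two neighbors.

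Let $Z^+_I(s)$ and $Z^-_I(s)$ be the points of $[0,4|I|]$ nearest to $F_I(s)-s$ and $E_I(s)-s$, respectively. The \emph{deficit} of $I$ is
\[
D(I)=\Big(\beta+8v-\frac{\E Z^+_I(0)}{|I|}\Big)^++\Big(\frac{\E Z^-_I(0)}{|I|}-\beta+8v\Big)^+ .
\]
It is bounded and depends only on the environment in $I$.

\begin{lemma}\label{l:edges}
Let $n$ be large, let $I$ be an $n$-block with children $I_1,\dots,I_{\ell_n}$, and suppose that $w:=\max\{n^\alpha R(I),L_n/n^3\}\le L_n$. For each $s$, with probability at least $1-\exp(-n^\alpha/3)$,
\[
F_I(s)\ge s+\sum_jZ_j^+-4\ell_nw,\qquad E_I(s)\le s+\sum_jZ_j^-+4\ell_nw .
\]
Here, for each sign, the variables $Z_j^\pm$ are independent and distributed as $Z^\pm_{I_j}(0)$.
\end{lemma}

\begin{proof}
Write $I_j=[x_{j-1},x_j]$. By Lemmas~\ref{l:tame} and \ref{l:R}(a), two things hold with the stated probability. The box $I\times[s-nL_n,s+nL_n]$ is $w$-tame. Also, in this box every $x_j$ is visited by a crossing of $I$ during every time interval of length $w$.

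Put $t_0=s-w$, $Z_j^+=Z^+_{I_j}(t_{j-1})$ and $t_j=t_{j-1}+Z_j^+-w$. The time $t_{j-1}$ is determined by the earlier children, so the $Z_j^+$ have the required law. We show by induction that some crossing of $I$ with entry at most $s$ visits $x_j$ at or after time $t_j$. This is clear for $j=0$.

Let $\gamma$ be such a crossing for $j-1$, and suppose that it does not work for $j$. Then $Z_j^+>0$, and $\gamma$ passes from $x_{j-1}$ to $x_j$ during $[t_{j-1},t_j)$. Meanwhile it meets a crossing of $I_j$ that enters by time $t_{j-1}$ and exits at or after $t_j+w$. Let $\gamma^*$ be the path obtained by switching to that crossing. Take a crossing $\gamma'$ of $I$ that visits $x_j$ during $[t_j,t_j+w]$. If $\gamma'$ enters by time $s$, we are done. Otherwise $\gamma'$ starts to the left of $\gamma^*$, and is weakly to its right at the time of this visit. So we can switch from $\gamma^*$ to $\gamma'$.

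For the second inequality put $t_0=s+w$, $Z_j^-=Z^-_{I_j}(t_{j-1}+w)$ and $t_j=t_{j-1}+Z^-_j+3w$. We show that some crossing of $I$ with entry at least $s$ visits $x_j$ by time $t_j$. Let $\gamma$ be such a crossing for $j-1$, and suppose that it does not work for $j$. By tameness, $Z_j^-<4|I_j|$, and $\gamma$ is to the right of $x_{j-1}$ from time $t_{j-1}+w$ on. It is therefore overtaken by a crossing of $I_j$, and switching gives a path $\gamma^*$ that reaches $x_j$ by time $t_j-2w$. Take a crossing $\gamma'$ of $I$ that visits $x_j$ during $[t_j-w,t_j]$. By tameness it first reaches $x_j$ after $t_j-2w$. Either $\gamma'$ enters at or after time $s$, or $\gamma^*$ overtakes it and we switch.
\end{proof}

Taking expectations, we obtain for large $n$ and every $n$-block $I$
\begin{equation}\label{e:D}
D(I)\le\frac1{\ell_n}\sum_jD(I_j)+C\min\Big\{1,\frac{n^{2\alpha}R(I)}{L_n}\Big\}+\frac C{n^2}.
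\end{equation}

\begin{defin}
An $n$-block $I$ is \emph{good} if $R(3I)\le n^{-3\alpha}L_n$ and the average deficit of its children is at most $v$. Otherwise it is \emph{bad}. We write $q_n$ for the $\PP$-probability that a given $n$-block is bad.
\end{defin}

Whether $I$ is good depends only on the environment in $3I$.

We will steer paths along lines $t=t_0+\beta x$. All lines below have this slope, and distances to them are measured in the time direction. Let $W$ be an interval with $|W|\le n^{10}L_n$. An \emph{$n$-strip} over $W$ is the set of points of $W\times\RR$ within $nL_n$ of a line, its \emph{axis}. The strip is \emph{regular} if the following hold, the last two for every good $n$-block $I$ with $3I\subseteq W$.
\begin{enumerate}
\item[(R1)] The strip is $vL_n$-tame as far as paths inside $W$ are concerned.
\item[(R2)] Suppose that a crossing of $I$ enters in the strip at time $s$, that a crossing of $I$ exits in the strip at time $t$, and that $|t-s-\beta L_n|\le4vL_n$. Then some crossing of $I$ has entry $s$ and exit $t$.
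\item[(R3)] Inside the strip, each endpoint of $I$ is visited by a crossing of $3I$ during every time interval of length $vL_n$.
\end{enumerate}
Regularity depends only on the graphical representation in $W$.

\begin{lemma}\label{l:reg}
For large $n$, an $n$-strip is regular with probability at least $1-\exp(-n^{\alpha/2})$.
\end{lemma}

\begin{proof}
Lemmas~\ref{l:tame} and \ref{l:R}(a) take care of (R1) and (R3). For a good block, Lemma~\ref{l:edges} applies with $\ell_nw\le2n^{-\alpha}L_n$. By Hoeffding's inequality,
\[
F_I(s)-s\ge(\beta+5v)L_n\quad\text{and}\quad E_I(s)-s\le(\beta-5v)L_n
\]
except with probability $C\exp(-cn^\alpha)$. Use this for all $s$ in a grid of mesh $vL_n$. Then (R2) follows from monotonicity in $s$ and Lemma~\ref{l:link}. The number of blocks and grid points is polynomial in $n$.
\end{proof}

In a regular strip we can perform the following \emph{steering step}. Fix a line within $nL_n/2$ of the axis. Let $I=[x,y]$ be a good block with $3I\subseteq W$, and suppose that a crossing of $I$ enters within $2vL_n$ of the line. By (R3), some crossing $\gamma$ of $3I$ visits $y$ within $vL_n$ of the line. By (R1), all its visits to $y$ are within $2vL_n$ of the line, and it does not return to $x$ after the first of them. By (R2), we can join the given entry to that first visit, and then follow $\gamma$. The resulting path stays to the right of $x$ and within $CL_n$ of the line. It ends with a crossing of the next block, which again enters within $2vL_n$ of the line. So the step can be repeated for as long as the blocks are good. By reflection, it can also be performed backwards.

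\begin{lemma}\label{l:tube}
There is a constant $C_1$ such that the following holds for large $n$ and $|W|\le n^9L_n$.
\begin{enumerate}
\item[(a)] If no bad $n$-block meets $W$, then $R(W)\le C_1L_n$.
\item[(b)] Suppose that all bad $n$-blocks meeting $W$ lie in an interval $W'$ that meets $W$, with $|W'|\le20L_n$. Let $W^*$ be the part of $W$ within distance $2L_n$ of $W'$. If $R(W^*)\le n^9L_n$, then $R(W)\le C_1\max\{R(W^*),L_n\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an $n$-strip over the $3L_n$-neighborhood of $W$. If it is regular, then in case (a) we can start from a crossing provided by (R3) and steer through $W$ along the axis. So (a) follows from Lemma~\ref{l:R}(b).

In case (b), with probability at least
\[
1-e^{-L_n/R(W^*)}-\exp(-n^{\alpha/2})\ge c\min\{1,L_n/R(W^*)\},
\]
the strip is regular and some crossing of $W^*$ enters within $L_n$ of the axis. By (R1), this crossing stays within $CL_n$ of the axis. On each side where $W$ extends beyond $W^*$, it crosses a good block that does not meet $W'$. We steer outwards from that block. This gives a crossing of $W$ within $CL_n$ of the axis, and Lemma~\ref{l:R}(b) applies again.
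\end{proof}

Call a site $x$ \emph{$(n,N)$-clear} if, for $n\le i\le N$, all $i$-blocks contained in $[x+L_i,x+4L_{i+1}]$ are good. This depends only on the environment to the right of $x$, and it fails with probability at most $\sum_{i=n}^N4\ell_{i+1}q_i$.

\begin{lemma}\label{l:escape}
Let $n$ be large and let $x$ be $(n,N)$-clear. For each $s$ there is an event $A(x,s)$, determined by the graphical representation in $[x,\infty)$ and of probability at least $1-\exp(-n^{\alpha/3})$, on which the following holds. If a crossing of $[x,x+3L_n]$ enters within $30L_n$ of $s$, then some crossing of $[x,x+3L_{N+1}]$ has the same entry.
\end{lemma}

\begin{proof}
Let $A(x,s)$ be the event that, for $n\le i\le N$, the $i$-strip over $[x,x+5L_{i+1}]$ with axis through $(x,s)$ is regular. A crossing of $[x,x+3L_i]$ with the given entry stays within $CL_i$ of the axis, and it crosses an $i$-block contained in $[x+L_i,x+3L_i]$. Steering from that block gives a crossing of $[x,x+3L_{i+1}]$ with the same entry. Now use induction on $i$.
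\end{proof}

Suppose that $0$ is $(n,N)$-clear and that $\lambda_x\ge\Lambda$ on all edges of $[0,3L_n]$. For large $n$, Lemmas~\ref{l:tame}, \ref{l:clean} and \ref{l:escape} give $\pi[0,3L_{N+1}]\ge1-\epsilon/2$. Hence, for large $n$ and all $N\ge n$,
\begin{equation}\label{e:start}
\PP\big[\,\pi[0,L_{N+1}]<1-\epsilon/2\,\big]\le3L_n\PP[\lambda_0<\Lambda]+\sum_{i=n}^N4\ell_{i+1}q_i .
\end{equation}

The following proposition is the main step. It says that survival alone makes bad blocks rare.

\begin{prop}\label{p:main}
There are $n_0$ and $p\in(0,1)$, depending only on $\epsilon$, such that if \eqref{e:hyp} holds, $\PP[\lambda_0<\Lambda]\le p$ and $\theta>0$, then
\[
\sum_{n=J}^{2J}q_n\le J^{-1/6}\qquad\text{for all }J\ge n_0 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:gap}]
Suppose that $\theta>0$. By Proposition~\ref{p:main}, the sum in \eqref{e:start} is at most $Cn^{\alpha-1/6}$. Fix a large $n$ for which this is at most $\epsilon/4$, and decrease $p$ so that $3L_np\le\epsilon/4$. A process that reaches arbitrarily distant sites never becomes empty. Letting $N\to\infty$ in \eqref{e:start} therefore gives $\theta\ge(1-\epsilon/2)^2\ge1-\epsilon$.
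\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $\lambda^*=\Lambda/p$, let $\delta<p$, and put $b_0=\delta/(4\Lambda)$. For $u\le\lambda$ we have $\PP[\lambda_0\le u]=(u/\lambda-\delta)^+/(1-\delta)\le u/\lambda$. So for $b\le b_0$ and $\lambda^*\le\lambda\le2\Lambda/\delta$, both \eqref{e:hyp} and $\PP[\lambda_0<\Lambda]\le p$ hold. By Lemma~\ref{l:clean}, $\lambda_c\le\Lambda/\delta$.

We claim that $\theta(\lambda^*)=0$ when $\delta$ is small. Choose $J\ge n_0$ such that $J(1-e^{-1/(2\lambda^*)})>1$, and let $\delta\le1/(2\lambda^*L_{2J})$. Since $R([x,x+1])=1/\lambda_x$, an $n$-block is bad if it contains an edge with $\lambda_x\le1/L_n$. For $n\le2J$, a given edge has this property with probability at least $1/(2\lambda^*L_n)$. Hence $\sum_{n=J}^{2J}q_n>1$, and the claim follows from Proposition~\ref{p:main}.

Thus $\lambda^*\le\lambda_c\le\Lambda/\delta$, and Theorem~\ref{t:gap} gives $\theta(\lambda)\ge1-\epsilon$ for $\lambda_c<\lambda\le2\Lambda/\delta$. The function $\theta$ is the infimum over $t$ of the continuous functions $\lambda\mapsto\EE\P[\xi_t^{\{0\}}\ne\emptyset]$. It is therefore upper semicontinuous, and $\theta(\lambda_c)\ge1-\epsilon$.

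By ergodicity, at $\lambda_c$ almost every environment has a site $x>0$ from which the process survives. Since $0$ infects $x$ with positive probability, the process survives from $0$ as well. Finally, under the upper invariant measure, the origin is infected with the probability that $(0,0)$ is reached by paths from arbitrarily early times. By reflection, the mean of this probability is $\theta$.
\end{proof}

\section{Proof of Proposition \ref{p:main}}

Take $n_0$ large, then $n_1\ge8n_0$ large, and then $p$ small. We prove by induction on $N$ that
\begin{equation}\label{e:ind}
\sum_{n=J}^{\min\{2J,N\}}q_n\le J^{-1/6}\qquad\text{for all }J\ge n_0 .
\end{equation}
Write $d_n$ for the mean deficit of an $n$-block. By Lemma~\ref{l:clean}, a block $I$ of level $n\ge n_0$ is good and has deficit at most $v/8$ if $\lambda_x\ge\Lambda$ throughout $3I$. So we can choose $p$ such that \eqref{e:ind} holds for $N\le n_1$, such that $d_n\le v/4$ for $n_0\le n\le n_1$, and such that $3L_{n_1}p\le1/n_1$.

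Now let $N>n_1$ and assume \eqref{e:ind} for $N-1$. Only $N/2\le J\le N$ needs to be considered, and we fix such a $J$. It is large because $n_1$ is. No constant below depends on $n_1$, $N$ or $J$. Fix an integer $K\ge\max\{30,2C_1\}$ and put
\[
\phi_n(G)=\PP\big[\,R([0,KL_n])\ge GL_n\,\big],\qquad r=L_{\lfloor J/2\rfloor},\qquad\zeta=1-\alpha/5 .
\]
Note that $L_i\ge L_{N+1}^{1/10}$ for $i\ge J/4$. At these levels, tameness of a box of size $CL_{N+1}$ therefore fails with probability less than $L_N^{-10}$.

The plan is as follows. Resistance is what decides whether a block is good, but it is the expected number of crossings that is submultiplicative. We first show that a large resistance is usually caused by a short interval for which this expectation is correspondingly small. We then show that survival makes such intervals rare.

\begin{lemma}\label{l:crude}
For $J\le n\le N$ we have $q_n\le\phi_n(n^{-3\alpha})+\exp(-cn^\alpha)$. Moreover,
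\begin{equation}\label{e:Q}
\sum_{J/4\le n\le N}q_n\le CJ^{4\alpha-1/6}.
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be an $n$-block with $n_1<n<N$. Let $i\in\{1,\dots,1000\}$ be the largest number such that no bad $(n-i)$-block meets $I$, and let $i=0$ if there is none. By Lemma~\ref{l:tube}(a), the minimum in \eqref{e:D} is at most $Cn^{(2-i)\alpha}$. A given value $i<1000$ has probability at most $Cn^{(i+1)\alpha}q_{n-i-1}$. Hence
\[
d_n\le d_{n-1}+Cn^{3\alpha}\sum_{i=1}^{1000}q_{n-i}+Cn^{-2}.
\]
By the induction hypothesis, $d_n\le v/4+Cn_1^{3\alpha-1/6}\le v/2$ for $n_0\le n<N$. The deficits of the children of a block are i.i.d., so the first claim follows from Hoeffding's inequality. Lemma~\ref{l:tube}(a) gives $\phi_N(N^{-3\alpha})\le CN^{4\alpha}q_{N-4}$. Together with the induction hypothesis, this yields \eqref{e:Q}.
\end{proof}

We will reveal the environment from left to right and watch crossing probabilities decrease.

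\begin{defin}
Let $S(y)$, $y\ge0$, be a nonincreasing sequence with $S(0)\ge1$, such that $S(y)$ is determined by the environment in $[0,y]$. Let $\tau_i$ be the first $y$ with $S(y)\le4^{-i}/2$. We call $S$ a \emph{profile} if
\begin{enumerate}
\item[(P1)] given the environment in $[0,y-1]$, $S(y)$ is a nonnegative, concave, nondecreasing function of $\lambda_{y-1}$, and is at least $\min\{S(y-1),1\}\lambda_{y-1}/(1+\lambda_{y-1})$;
\item[(P2)] $S(z)\ge S(y)\,\pi[y,z]$ for $z\ge y\ge\tau_0$.
\end{enumerate}
Let $\mathcal G_i$ be generated by $\tau_i$ and the environment in $(-\infty,\tau_i-1]$.
\end{defin}

Both $\pi[0,y]$ and $S^w_0(y)$, $w\ge1$, are profiles. This follows from \eqref{e:super} and the fact that each has the form $\E[1-\exp(-\lambda_{y-1}U)]$, where $U$ is an occupation time of the site $y-1$ that does not involve the last edge.

\begin{lemma}\label{l:tail}
Let $T\le L_{N+1}$. Then $\EE[\,\pi[0,T]^{-\zeta}\,]\le4$. If $S$ is a profile, $B\in\mathcal G_i$ and $B\subseteq\{\tau_i\le T\}$, then for all $G>0$
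\[
\PP\big[\,B,\ S(T)\le4^{-i}/G\,\big]\le CG^{-\zeta}\,\PP[B].
\]
\end{lemma}

\begin{proof}
We first bound the overshoot below the level $l=4^{-i}/2$. Fix the environment to the left of $y-1$, with $S(y-1)>l$. The event $\{\tau_i=y\}$ has the form $\{\lambda_{y-1}\le u\}$. Put $u'=\min\{u,1\}$. By (P1), $S(y)\ge\frac l2\min\{1,\lambda_{y-1}/u'\}$; we use concavity if $u\le1$ and the lower bound if $u>1$. By \eqref{e:hyp}, $\PP[\lambda_{y-1}\le au'\mid\lambda_{y-1}\le u]\le a$. Hence
\begin{equation}\label{e:over}
\EE\big[\,(l/S(\tau_i))^\zeta\mid\mathcal G_i\,\big]\le\frac2{1-\zeta}\qquad\text{on }\{\tau_i<\infty\}.
\end{equation}

Now take $S(y)=\pi[0,y]$. By \eqref{e:start} with $n=n_1$, the induction hypothesis and \eqref{e:Q},
\begin{equation}\label{e:half}
\PP\big[\,\pi[0,L_{N+1}]\le1/2\,\big]\le Cn_1^{5\alpha-1/6}\le(1-\zeta)/8 .
\end{equation}
So $\EE[\,\pi[0,\tau_0]^{-\zeta};\tau_0\le T\,]\le1/2$. Start afresh at $\tau_0$ and repeat until $T$ is passed. By \eqref{e:super}, $\pi[0,T]$ is at least half the product of the values of $\pi$ over the completed stages. Hence $\EE[\,\pi[0,T]^{-\zeta}\,]\le2\sum_{k\ge0}2^{-k}=4$. The last claim follows from this, (P2), \eqref{e:over} and Markov's inequality.
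\end{proof}

Next we show that a path which gets a moderate distance into fresh territory usually gets all the way. Put $n'=\lfloor J/2\rfloor-1$ and $r'=3L_{n'}$. Call $y$ \emph{safe} if it is $(n',N)$-clear and $\pi[y,y+r']\ge1/J$. This depends only on the environment to the right of $y$. By \eqref{e:Q} and Lemma~\ref{l:tail},
\begin{equation}\label{e:safe}
\PP[\,y\text{ is not safe}\,]\le CJ^{5\alpha-1/6}.
\end{equation}

\begin{lemma}\label{l:safe}
Let $0\le x<y\le L_{N+1}$ and $u\le L_{N+1}$. If $y$ is safe, then
\[
S^u_x(y+3L_{N+1})\ge\tfrac12S^u_x(y+r')-L_N^{-10}.
\]
\end{lemma}

\begin{proof}
Let $U$ and $U'$ be the events whose probabilities are $S^u_x(y+r')$ and $S^u_x(y+3L_{N+1})$. Condition on the marks and arrows that determine the crossings of $[x,y]$. Let $H$ be the set of exits of those crossings that enter during $[0,u]$. If $H$ is empty, then $U$ fails. Otherwise let $H'$ be a maximal subset of $H$ with spacings at least $20L_{n'}$.

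Suppose that $|H'|\le J^2$. The conditional probability of $U$ is at least $\pi[y,y+r']\ge1/J$. A crossing that realizes $U$ first visits $y$ at a time in $H$. If $[x,y]\times[0,10L_{N+1}]$ is $L_{n'}$-tame, its last visit to $y$ is within $21L_{n'}$ of $H'$. If also all the events $A(y,s)$, $s\in H'$, of Lemma~\ref{l:escape} occur, then $U'$ occurs. The conditional probability that one of them fails is at most $J^2\exp(-(n')^{\alpha/3})\le1/(2J)$.

Suppose that $|H'|>J^2$, and choose $J^2$ points $s\in H'$. From each $(y,s)$, a path inside $[y,y+r']$ reaches $y+r'$ within time $13L_{n'}$ with probability at least $1/(2J)$. These events are independent. Using the events $A(y,s)$ again, we see that $U'$ has conditional probability at least $1/2$.

The lemma follows by averaging and subtracting the probability that tameness fails.
\end{proof}

For $J-1000\le n\le N$, put $w=KL_n$ and $T=2w$. Then $r$ divides $w$, and $3w\le L_{N+1}$. We use two profiles at level $n$:
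\begin{equation}\label{e:profiles}
S(y)=S^w_0(y)\qquad\text{and}\qquad S(y)=\frac wr\min\{S^r_x(y):0\le x\le y,\ x<\tau_0\}.
\end{equation}
In the second, new starting points $x$ are admitted until the value first falls to $1/2$ or below. It is a profile because (P1) and (P2) are preserved by taking minima.

If $S^u_x(y)\le u/(2w)$ with $u\le w$, then $R([x,y])\ge w$ by Lemma~\ref{l:R}(a). Since $w>C_1L_n$, Lemma~\ref{l:tube}(a) gives for both profiles
\begin{equation}\label{e:tau}
\PP[\,\tau_0\le T\,]\le Cq_n\le1/2 .
\end{equation}
The next lemma says that a profile which falls far usually does so within a distance $r$.

\begin{lemma}\label{l:drop}
For both profiles in \eqref{e:profiles} and $32\le G\le J^7$,
\[
\PP\big[\,S(T)\le1/G,\ S(\tau_0-1+r)>16/G\,\big]\le CG^{-\zeta}J^{6\alpha-1/6}q_n .
\]
\end{lemma}

\begin{proof}
Let $k$ be the largest integer with $4^{-k}/2\ge1/G$, and put
\[
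B_i=\{\tau_{i+1}>\tau_i+r',\ \tau_{i+2}\le T\}\in\mathcal G_{i+2},\qquad0\le i\le k-2 .
\]
Suppose that $S(T)\le1/G$ and no $B_i$ occurs. Then $\tau_{k-1}\le\tau_0+kr'\le\tau_0-1+r$, because $k\le C\log J$ and $r\ge cJ^\alpha r'$. Hence $S(\tau_0-1+r)\le16/G$.

Suppose that $\tau_i\le T$ is safe and $\tau_{i+1}>\tau_i+r'$. Apply Lemma~\ref{l:safe} to each starting point; the term $L_N^{-10}$ is negligible. We get $S(T)\ge S(\tau_i+r')/3>4^{-i-2}/2$. So on $B_i$ the site $\tau_i$ is not safe. By \eqref{e:safe}, \eqref{e:tau} and Lemma~\ref{l:tail},
\[
\PP[B_i]\le CJ^{5\alpha-1/6}\,\PP[\tau_i\le T]\le CJ^{5\alpha-1/6}4^{-i\zeta}q_n .
\]
A second application of Lemma~\ref{l:tail} gives $\PP[B_i,\ S(T)\le1/G]\le CG^{-\zeta}J^{5\alpha-1/6}q_n$. Now sum over $i$.
\end{proof}

We use this to move a large resistance into a shorter interval.

\begin{lemma}\label{l:shrink}
For $J-996\le n\le N$ and $n^{-3\alpha}\le G\le J^6$,
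\[
\phi_n(G)\le Cn^{4\alpha}\phi_{n-4}(cn^{4\alpha}G)+CG^{-\zeta}J^{12\alpha-1/6}(q_n+q_{n-4}).
\]
\end{lemma}

\begin{proof}
In this proof, blocks are $(n-4)$-blocks and $L=L_{n-4}$. Let $B$ be the event that $[0,T]$ meets two bad blocks whose indices differ by at least $3$. By independence and \eqref{e:Q},
\[
\PP[B]\le CJ^{8\alpha}q_{n-4}^2\le CJ^{12\alpha-1/6}q_{n-4}.
\]
Say that we are in the \emph{local case} if some $W\subseteq[0,T]$ has $R(W)\ge cGL_n$, and the bad blocks meeting $W$ lie in an interval of length $20L$. Since $GL_n/L\ge cn^\alpha$, Lemma~\ref{l:tube} then gives an interval of length at most $24L$ and resistance at least $cGL_n$, with a smaller $c$. It lies in one of $Cn^{4\alpha}$ fixed translates of $[0,KL]$. So the first term of the claimed bound covers the local case.

Assume that $R([0,w])\ge GL_n$. If $B$ fails, we are in the local case. This proves the lemma when $G$ is bounded by a constant, so let $G$ be large.

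Take $S=S^w_0$. By Lemma~\ref{l:R}(c), $S(w)\le C/G$, and in particular $\tau_0\le w$. By Lemma~\ref{l:drop} we may assume that $S(\tau_0-1+r)\le C/G$. Then $R([0,\tau_0-1+r])\ge cGL_n$ by Lemma~\ref{l:R}(a). Since $r\le L$, we are in the local case unless a bad block meets $[0,\tau_0-10L]$.

Suppose that there is such a block and that $B$ fails. Then Lemma~\ref{l:tube}(b) applies to $W=[0,T]$ with $W^*\subseteq[0,\tau_0-1]$. Since $S(\tau_0-1)>1/2$, Lemma~\ref{l:R}(c) gives $R(W^*)\le CL_n$. Hence $R([0,T])\le CL_n$ and $S(T)\ge c$. So there is a constant $j$ for which the event
\[
\{\,\tau_j\le T,\ \text{a bad block meets }[0,\tau_0-10L]\,\}
\]
is contained in $B$. This event belongs to $\mathcal G_j$. By Lemma~\ref{l:tail}, it occurs together with $S(T)\le C/G$ with probability at most $CG^{-\zeta}\PP[B]$.
\end{proof}

We now pass from probabilities to expectations. A \emph{cell} is a time interval $[kr,(k+1)r)$. The next lemma shows that after an abrupt fall, the exits of the remaining crossings occupy only a few cells.

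\begin{lemma}\label{l:tight}
Outside an event of $\PP$-probability at most $e^{-J}$, the following holds. Let $0\le x\le y$, $z=y+r\le L_{N+1}$ and $r\le u\le L_{N+1}$, and suppose that $S^u_x(z)\le J^{-4}S^u_x(y)$. Then
\begin{enumerate}
\item[(a)] $R([z-t,z])\ge J^{3/2}t$ for $2r\le t\le z-x$;
\item[(b)] the expected number of cells containing the exit of a crossing of $[x,z]$ that enters during $[0,u]$ is at most $CS^u_x(z)+L_N^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $z$ and $t$, let $i$ be the largest level with $L_i\le t/J^2$. Then $J/4\le i\le N$ and $L_i\ge ctJ^{-2-\alpha}$. By \eqref{e:Q} and \eqref{e:half}, an $i$-block $[x_1,x_2]$ is good and has $\pi[x_1,x_2]\ge1/2$ with probability at least $1/2$. The interval $(z-t,z-t/2]$ contains at least $J^2/8$ blocks for which these events are independent. There are at most $\exp(CJ\log J)$ pairs $(z,t)$. So outside an event of probability $e^{-J}$, such a block $I=[x_1,x_2]$ exists for every pair.

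(a) Take the $i$-strip over $3I$ with axis through $(x_1,0)$. Suppose that it is regular and $vL_i$-tame, that $(x_1,0)$ is connected to the site $x_2$ inside $I$, and that a crossing of $[z-t,z]$ visits $x_2$ within $vL_i$ of the axis. As in the steering step, $(x_1,0)$ is then connected to the site $z$ inside $[x_1,z]$. Since $x<x_1\le y$, \eqref{e:super} and the Harris inequality give
\[
J^{-4}\ge\pi[x_1,z]\ge\tfrac12\big(1-e^{-vL_i/R([z-t,z])}\big)-2\exp(-i^{\alpha/2}).
\]
Thus $R([z-t,z])\ge cJ^4L_i\ge J^{3/2}t$.

(b) Consider only crossings of $[x,z]$ that enter during $[0,u]$. Let $U_Q$ be the event that one of them exits in the cell $Q$. Assume that $[x,z]\times[0,10L_{N+1}]$ is $r$-tame. Suppose that $\gamma$ exits in $Q$ and that $\gamma'$ exits at distance at least $40r$ from $Q$.

If $\gamma$ and $\gamma'$ have a common point, let $z-d$ be the largest site of such a point. By tameness, their exits differ by less than $4d+r$, so $d\ge8r$. Choose $t=2^kr$ with $d/2\le t<d$. Then $\gamma'$ contains a crossing of $[z-t,z]$ that is disjoint from $\gamma$ and exits within $9t$ of $Q$. If there is no common point, $\gamma'$ itself is disjoint from $\gamma$.

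There are at most $CJ\log J$ possible values of $t$. By the BK inequality, Lemma~\ref{l:R}(c) and part (a), the box is tame and such a pair $\gamma,\gamma'$ exists with probability at most
\[
\P[U_Q]\,\big(S^u_x(z)+CJ^{-1/2}\log J\big)\le\P[U_Q]/2 .
\]
In any realization there are at most $100$ cells $Q$ for which $U_Q$ occurs and there is no such $\gamma'$. Summing over the cells in $[0,10L_{N+1}]$ gives $\sum_Q\P[U_Q]\le200S^u_x(z)+L_N^{-4}$. By Lemma~\ref{l:tame}, the later cells contribute at most $L_N^{-4}$.
\end{proof}

Let $m(I)$ be the expected number of cells containing the exit of a crossing of $I$ that enters during $[0,r)$. By invariance under time shifts, $m$ is unchanged by reflection. We have
\begin{equation}\label{e:m}
m(I)\le C(1+|I|/r),\qquad m([x,z])\le3\,m([x,y])\,m([y,z]).
\end{equation}
The first bound follows from Lemma~\ref{l:tame}. For the second, cut a crossing at its first and last visits to $y$, and apply the BK inequality to the three pieces. If these visits are $k\ge2$ cells apart, the middle piece has probability at most $Cre^{-(k-1)r/12}$. These bounds sum to less than $1$.

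\begin{defin}
Let $J\le n\le N$ and $w_n=KL_{n-1000}$. An interval $[x,z]$ of length at most $3w_n$ is an \emph{$n$-barrier} if
\[
m([x,z])\le r/L_{n-4}\qquad\text{and}\qquad R([x,x+t])\ge t\quad\text{for }2r\le t\le z-x .
\]
Put $f_n=(L_{n-4}/w_n)\,\PP[\,[0,3w_n]\text{ contains an $n$-barrier}\,]$.
\end{defin}

\begin{lemma}\label{l:barrier}
For $J\le n\le N$,
\[
q_n\le CJ^{4\alpha}f_n+CJ^{16\alpha-1/6}\sum_{i=0}^{1000}q_{n-i}+J^{-2}.
\]
\end{lemma}

\begin{proof}
Start from Lemma~\ref{l:crude} and apply Lemma~\ref{l:shrink} $250$ times. After $i$ steps the argument $G_i$ is of order $n^{(4i-3)\alpha}$, and the accumulated factor is of order $n^{4i\alpha}$. By the choice of $\zeta$, we have $n^{4i\alpha}G_i^{-\zeta}\le CJ^{4\alpha}$ for $0\le i\le250$. So all error terms are of the allowed size. It remains to bound $n^5\phi_{n-1000}(G)$, where $G=G_{250}$ is of order $n^{5-3\alpha}$.

We work at level $n-1000$, so $w=w_n$ and $T=2w_n$. The exceptional probabilities in Lemmas~\ref{l:drop} and \ref{l:tight}, multiplied by $n^5$, are also of the allowed size. We will ignore these exceptional events.

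Suppose that $R([0,w])\ge GL_{n-1000}$. By Lemmas~\ref{l:R}(c) and \ref{l:drop}, the first profile in \eqref{e:profiles} has $S(\tau_0-1)>1/2$ and $S(z)\le C/G$, where $z=\tau_0-1+r\le T$. So Lemma~\ref{l:tight}(b) applies with $u=w$. Sum over all time shifts of $[0,w]$ by multiples of $w$, and average over the $w/r$ cells in $[0,w]$. This shows that a given cell contains the exit of some crossing of $[0,z]$ with probability at most $Cr/(wG)$. The environment reflected in $T/2$ therefore belongs to the event
\[
X=\Big\{\frac wr\min_{0\le x\le T}S^r_x(T)\le\frac CG\Big\}.
\]

Now let $S$ be the second profile. A starting point $x\ge\tau_0$ uses only the environment to the right of $\tau_0$. Hence $\PP[X]\le\PP[S(T)\le C/G]+\PP[\tau_0\le T]\,\PP[X]$, and \eqref{e:tau} gives $\PP[X]\le2\,\PP[S(T)\le C/G]$.

Suppose that $S(T)\le C/G$. By Lemma~\ref{l:drop}, there is $x\le\tau_0-1$ with
\[
S^r_x(\tau_0-1)>\frac r{2w},\qquad S^r_x(z)\le\frac{Cr}{wG},\qquad\text{where }z=\tau_0-1+r\le3w .
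\]
Lemma~\ref{l:tight} applies with $u=r$. Since $wG\ge cn^\alpha L_{n-4}$, it shows that the reflection of $[x,z]$ in $3w/2$ is an $n$-barrier for the reflected environment. Finally, $n^5w_n/L_{n-4}\le CJ^{4\alpha}$.
\end{proof}

So far we have not used that $\theta>0$. It enters only through the next lemma. A \emph{stopping site} is a stopping time for the environment revealed from $0$ to the right, with values in $\{1,\dots,M\}\cup\{\infty\}$ for some finite $M$.

\begin{lemma}\label{l:apriori}
Every stopping site $\tau$ satisfies $\EE[\,1/m([0,\tau]);\tau<\infty\,]\le3$.
\end{lemma}

\begin{proof}
Suppose not. Then for some finite $M'$, the variable
\[
Y=\min\{1/(3m([0,\tau])),M'\}\,1_{\{\tau<\infty\}}
\]
has mean $\Gamma>1$. In this proof, constants may depend on everything except $k$. Apply the stopping rule $k$ times in succession, and let $\Pi$ be the product of the resulting copies of $Y$, with $\Pi=0$ if some stage does not stop. It depends on the environment in $[0,kM]$, has mean $\Gamma^k$, and is at most $(M')^k$. Splitting its range dyadically, we find $a\ge1$ such that $q:=\PP[\Pi\ge a]\ge\Gamma^k/(Cka)$.

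Run this experiment in $\lceil k/q\rceil$ consecutive intervals of length $kM$. With probability at least $1-e^{-k}$, one of them has $\Pi\ge a$. In that case \eqref{e:m} gives a site $y$ with
\[
m([0,y])\le\frac{Ck^2}{qa}\le Ck^3\Gamma^{-k}.
\]
Thus $\inf_ym([0,y])=0$ a.s. It follows that a.s.\ no cell contains entries of crossings of $[0,y]$ for all $y$. On the other hand, by Lemma~\ref{l:tame}, a surviving process started from $\{0\}$ reaches every $y>0$ and occupies $0$ only during a bounded time. This contradicts $\theta>0$.
\end{proof}

\begin{lemma}\label{l:sum}
We have $\sum_{n=J}^Nf_n\le CJ^{-1/3}$.
\end{lemma}

\begin{proof}
For a given interval of length $t\ge1$,
\begin{equation}\label{e:rate}
\PP[\,\text{the left end of some $n$-barrier lies in it}\,]\ge c\min\{1,f_nt/L_{n-4}\}.
\end{equation}
This follows from independence if $t\ge6w_n$, and from a union bound if $t<6w_n$.

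We first use one barrier. Fix $k\in[J,N]$. Call $I$ \emph{minimal} if $|I|\le3w_k$ and $m(I)\le r/L_{k-4}$, and no proper subinterval has these properties. Every $k$-barrier contains a minimal interval, so \eqref{e:rate} with $n=k$ also holds for minimal intervals. Given $r\le x_0<L_{k-4}$, let $x_0+A$ be the first left end of a minimal interval in $[x_0,\infty)$. If $A\le L_{k-4}$, let $\tau$ be the right end of this interval, and otherwise let $\tau=\infty$. Minimal intervals are not nested, so the first to start is the first to end. Hence $\tau$ is a stopping site.

By \eqref{e:m}, on $\{\tau<\infty\}$ we have
\[
\frac1{m([0,\tau])}\ge\frac{cL_{k-4}}{x_0+A}\,H(x_0),\qquad\text{where }H(x_0)=\max_{1\le z\le x_0}\frac1{m([0,z])}.
\]
The variables $A$ and $H(x_0)$ are independent. Also $4/(x_0+A)\ge\sum_t1_{\{A\le t\}}/t$, where $t$ runs over the numbers $2^ix_0\le L_{k-4}$, $i\ge0$. So Lemma~\ref{l:apriori} and \eqref{e:rate} yield
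\begin{equation}\label{e:key}
\min\{1,f_k\}\,\log(L_{k-4}/x_0)\;\EE H(x_0)\le C .
\end{equation}
Take $x_0=r$. Then $H(r)\ge c$ by \eqref{e:m}, and we get
\begin{equation}\label{e:point}
f_k\le C/J .
\end{equation}

To improve on this, we place a second barrier in front of the first. We claim that
\begin{equation}\label{e:H}
\EE H(L_j)\ge cJ\sum_{n=J}^jf_n\qquad\text{for }J\le j\le N .
\end{equation}
Let $g$ and $g'$ range over the integers in $[0.6J,0.9J]$. Let $X_g$ be the largest $L_{n-4}$, $J\le n\le j$, such that some $n$-barrier has its left end in $[L_g,2L_g]$. Let $X_g=0$ if there is none. Such a barrier ends before $L_j$, so \eqref{e:m} gives $H(L_j)\ge cX_g/L_g$. The $L_n$ grow at least geometrically, so \eqref{e:rate} and \eqref{e:point} give $\EE X_g\ge cL_g\sum_{n=J}^jf_n$.

Let $O_g$ be the event that $R([0,3L_{g'}])<L_{g'}$ for all $g'<g$. It is independent of $X_g$, and $\PP[O_g]\ge1-\sum_{g'}q_{g'}\ge1/2$ by \eqref{e:Q}. If $X_g>0$, then $R([0,3L_g])\ge L_g$. For a barrier of length at least $L_g$, this follows from the second condition in its definition. A shorter $n$-barrier $I$ lies in $[0,3L_g]$, and Lemma~\ref{l:R}(a) gives $R(I)\ge r/(2m(I))\ge L_{n-4}/2\ge L_g$. Hence the events $O_g\cap\{X_g>0\}$ are disjoint. Summing over $g$ proves \eqref{e:H}.

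Taking $x_0=L_j$ in \eqref{e:key}, we obtain
\begin{equation}\label{e:two}
f_k\,(k-4-j)\,J\sum_{n=J}^jf_n\le C\qquad\text{for }J\le j<k-4,\ k\le N .
\end{equation}
Let $\Sigma=\sum_{n=J}^Nf_n$. We may assume that $\Sigma\ge J^{-1/2}$. By \eqref{e:point}, there is $j$ with $\Sigma/4\le\sum_{n=J}^jf_n\le\Sigma/3$, and the next $\lceil cJ\Sigma\rceil+4$ terms add up to at most $\Sigma/3$. So some $k\ge j+4+cJ\Sigma$ has $f_k\ge\Sigma/(3J)$. Now \eqref{e:two} gives $J\Sigma^3\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
By Lemmas~\ref{l:barrier} and \ref{l:sum} and by \eqref{e:Q},
\[
\sum_{n=J}^Nq_n\le CJ^{4\alpha-1/3}+CJ^{20\alpha-1/3}+2J^{-1}\le CJ^{-7/30}.
\]
Since $J\ge n_1/2$ and $n_1$ is large, this is at most $J^{-1/6}$. So \eqref{e:ind} holds for $N$, and the induction is complete.
\end{proof}

Our proof needs one dimension, a strong drift and rare weak edges. It leaves two questions open.

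\medskip\noindent
Does the process \eqref{e:model} survive at $\lambda_c$ for all $\delta\in(0,1)$ and $b\in[0,1)$?

\medskip\noindent
Does the critical contact process on $\Z^d$, $d\ge2$, die out in every static i.i.d.\ environment with symmetric rates that are bounded and bounded away from zero?

\end{document}
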